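\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\tM{{\widetilde M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Transitivity of almost conformal Anosov diffeomorphisms]
{Transitivity of Anosov diffeomorphisms with an almost conformal unstable bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Anosov diffeomorphism, transitivity, quasiconformal distortion, global product structure, infranilmanifold.}
\subjclass[2020]{Primary: 37D20}

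\begin{abstract}
We study $C^1$ Anosov diffeomorphisms of a closed connected manifold whose iterates distort the unstable bundle at a small exponential rate. The unstable bundle may have any dimension. We prove that such a diffeomorphism is transitive, and that it is topologically conjugate to an affine automorphism of an infranilmanifold. The hypothesis is $C^1$-open and always holds in codimension one, so that the result extends the theorem of Franks and Newhouse.
\end{abstract}

\maketitle

\section{Introduction}

Every known Anosov diffeomorphism of a closed connected manifold is \emph{transitive}, that is, it has a dense orbit. Every known one is moreover topologically conjugate to an affine automorphism of an infranilmanifold. Whether these two facts always hold has been open since Smale's survey \cite{smale}. The answer is no for flows, by the example of Franks and Williams \cite{FW}.

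When nothing is assumed on the manifold, the positive results related to ours are of three kinds. Franks \cite{franks} and Newhouse \cite{newhouse} settled the case where one of the invariant bundles is a line bundle. Their transitivity statement was carried over to flows in dimension at least four by Verjovsky \cite{verjovsky}, and to actions of $\RR^k$ in dimension at least $k+3$ by Barbot and Maquera \cite{BM}. Next, Brin \cite{brin} and Brin--Manning \cite{BrM} treated diffeomorphisms with pinched Mather spectrum, a condition which compares the rates of expansion or contraction along \emph{different} orbits.

The third kind concerns conformal dynamics. Ghys \cite{ghys} classified, up to topological conjugacy, the transitive holomorphic Anosov diffeomorphisms of complex codimension one. J.~Zhang \cite{zhang2} recently removed transitivity from this theorem and made the conjugacy holomorphic. Outside the holomorphic category, Sadovskaya \cite{sad}, Kalinin--Sadovskaya \cite{KS} and Zhang \cite{zhang1} studied $C^\infty$ diffeomorphisms for which the \emph{distortion}
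$$
K_n=\max_{x\in M}\ \|Df^n|_{E^u(x)}\|\cdot\|(Df^n|_{E^u(x)})^{-1}\|
$$
is bounded. They obtain global stable holonomies, and a smooth classification when the stable distortion is bounded too. In these works transitivity is a hypothesis.

In codimension one $K_n=1$ for all $n$. One is thus led to ask whether a control of the distortion on one side is all that the theorem of Franks and Newhouse requires. We show that it is, and that the distortion need not even be bounded.

\begin{theorem}\label{thm:main}
Let $f$ be a $C^1$ Anosov diffeomorphism of a closed connected manifold such that $\frac1n\log K_n\to0$. Then $f$ is transitive, and it is topologically conjugate to an affine automorphism of an infranilmanifold.
\end{theorem}

This follows from a more precise statement, which allows exponential distortion. Let $m=\dim E^u$. Consider numbers $0<a_s\leq A_s$, $a_u>0$, $b\geq0$ and $C_0\geq 1$ such that, for all $n\geq0$,
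\begin{equation}\label{eq:rates}
\begin{array}{ll}
\|Df^n|_{E^s}\|\leq C_0e^{-a_sn},\qquad & \|Df^{-n}|_{E^s}\|\leq C_0e^{A_sn},\\[2pt]
\|Df^{-n}|_{E^u}\|\leq C_0e^{-a_un}, & K_n\leq C_0e^{bn}.
\end{array}
\end{equation}
We say that $f$ is \emph{almost conformal} if they can be chosen so that
\begin{equation}\label{eq:main}
2(m-1)\,b\,(A_s-a_s)<a_s\,a_u .
\end{equation}

\begin{theorem}\label{thm:main2}
Every almost conformal $C^1$ Anosov diffeomorphism of a closed connected manifold is transitive, and is topologically conjugate to an affine automorphism of an infranilmanifold.
\end{theorem}

Theorem~\ref{thm:main} is the case where $b$ can be taken arbitrarily small. Replacing $f$ by $f^{-1}$, one can of course put the hypothesis on the stable bundle.

For comparison, one of the two pinching inequalities of Brin and Manning reads $A_u(A_s-a_s)<a_sa_u$, where $A_u$ is the largest rate of expansion; the other one is obtained by exchanging the two bundles. One inequality gives transitivity \cite{brin}, and the two together give the conjugacy \cite{BrM}. In \eqref{eq:main}, the number $A_u$, which is at least $a_u$, is replaced by a multiple of $b$, which can be zero.

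The hypothesis of Theorem~\ref{thm:main} can be read on each periodic orbit separately.

\begin{corollary}\label{cor:periodic}
Let $f$ be a $C^2$ Anosov diffeomorphism of a closed connected manifold. Assume that for every periodic point $p=f^n(p)$ the eigenvalues of $Df^n|_{E^u(p)}$ have a common modulus, which may depend on $p$. Then $f$ is transitive and topologically conjugate to an affine automorphism of an infranilmanifold.
\end{corollary}

We can also remove transitivity from the smooth classification of \cite{KS,zhang1}.

\begin{corollary}\label{cor:smooth}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of a closed connected manifold, whose two bundles have dimension at least two and bounded distortion. Then $f$ is $C^\infty$ conjugate to an affine automorphism of a finite quotient of a torus.
\end{corollary}

The proof shares one idea with Barbot and Maquera \cite{BM}. They put on the unstable leaves a geometric structure preserved by the dynamics, and use it to control the holonomy of the stable foliation. Their structure is the affine structure of a line. Here its part is played by the conformal class of the metric on the leaves, which is only approximately preserved. Two new points have to be dealt with.

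\smallskip
-- \emph{Thin fingers.} A quantity invariant under holonomy bounds the ``mass'' of the image of an unstable ball. On a line this bounds its length. In higher dimension the image could be a long thin finger. We show that producing a finger of length $D$ costs a distortion which is a power of $D$ (Lemma~\ref{lem:thin}). On the other hand, a holonomy along which all images have diameter at most $D$ has a distortion bounded by a smaller power of $D$. Hence $D$ is bounded (Proposition~\ref{prop:slide}).

\smallskip
-- \emph{Reaching the boundary.} Without transitivity, the mass is known to be finite only on some open set. We therefore apply the estimate to domains, shaped by the dynamics, which touch the boundary of this open set (Definition~\ref{def:domain}).

\smallskip
Several tools come from earlier work. Our ``mass'' is a rough version of the measures of Margulis \cite{margulis} and Ruelle--Sullivan \cite{RS}. Such measures were used to prevent a holonomy from escaping to infinity by Ghys \cite{ghys} and, in codimension one, by Hiraide \cite{hiraide}. Lemma~\ref{lem:tracks} is the rectangle estimate which underlies \cite{brin}, and Lemma~\ref{lem:thin} is an instance of the classical length--area method. The final step is a theorem of Hammerlindl \cite{ham}, which builds on \cite{BrM} and on Gromov's theorem on groups of polynomial growth.

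Section~\ref{sec:prelim} contains the conventions and two general estimates. Some examples are given in \S\ref{sec:examples}. In \S\ref{sec:sliding} we show that certain domains in the unstable leaves can be moved along every stable path. Theorem~\ref{thm:main2} and its corollaries are proved in \S\ref{sec:proof}. We end in \S\ref{sec:conclusion} with some comments and a conjecture.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notations}
Let $f$ be an almost conformal Anosov diffeomorphism of $M$. We work in the universal covering $\tM$, and we still write $f$ for a lift of the diffeomorphism. The lifted foliations are $\cF^s$ and $\cF^u$. Their leaves are complete and diffeomorphic to Euclidean spaces, and their intrinsic distances are $d_s$ and $d_u$. We write $B(x,r)$ and $\bar B(x,r)$ for the open and closed balls \emph{in the leaf} $\cF^u(x)$. Diameters and neighborhoods of subsets of an unstable leaf are taken with respect to $d_u$. The letter $C$ denotes constants which depend only on $f$, on the metric and on the chosen exponents.

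What we shall prove concerns the two foliations, and \eqref{eq:main} is inherited by the iterates of $f$. Passing to an iterate, we can thus assume that $Df|_{E^s}$ and $Df^{-1}|_{E^u}$ have norm at most $1/4$. Let $\Lambda\geq4$ be a bound for $\|Df^{\pm1}\|$. After multiplying the metric by a large constant, we can also assume that every ball $B(x,10)$ has a $C^1$ chart into $\RR^m$, centered at $x$, which is $1.1$-bi-Lipschitz. We set
$$
\kappa=\frac{A_s-a_s}{a_sa_u}.
$$
By \eqref{eq:main} we can fix a number $c$ such that
\begin{equation}\label{eq:c}
c>2(m-1)b\qquad\text{and}\qquad c\kappa<1 .
\end{equation}

The \emph{dilatation} of a $C^1$ embedding $g$ between manifolds of dimension $m$ is the supremum of $\|Dg\|\cdot\|(Dg)^{-1}\|$. On an unstable leaf, $f^n$ and $f^{-n}$ have dilatation at most $C_0e^{bn}$.

The classification part of Theorem~\ref{thm:main2} will come from the following result.

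\begin{theorem}[Hammerlindl \cite{ham}]\label{thm:ham}
Assume that for all $x,y\in\tM$ the leaves $\cF^s(x)$ and $\cF^u(y)$ meet in exactly one point $z$, and that $d_s(x,z)+d_u(z,y)$ is bounded by a fixed polynomial in $d(x,y)$. Then the Anosov diffeomorphism is topologically conjugate to an affine automorphism of an infranilmanifold.
\end{theorem}

\subsection{Holonomies and slidings}\label{sub:hol}
We recall some standard consequences of the local product structure and of the compactness of $M$.

Given $R\geq1$ and $\eps>0$, if $y$ is close enough to $x$, uniformly in $x$, then following the local stable leaves defines an embedding $B(x,R)\to\cF^u(y)$. We call it the \emph{local holonomy} from $x$ to $y$. It moves each point by at most $\eps$ in its stable leaf, it sends $x$ within $\eps$ of $y$, and it changes the distance $d_u$ by at most $\eps$. Local holonomies are compatible with composition.

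A \emph{holonomy} is an embedding of an open subset of an unstable leaf into an unstable leaf which is a finite composition of restrictions of local holonomies. We call it \emph{short} if it moves each point by at most $\delta_0$ in its stable leaf. Here $\delta_0>0$ is fixed so small that every short holonomy $h$ has the following properties, for every $x$ in its domain.

\begin{itemize}
\item[(H1)] On a connected subset of its domain which contains $x$ and lies in $B(x,4\Lambda)$, the map $h$ is the local holonomy from $x$ to $h(x)$, and it changes distances by at most $1/100$. In particular, if $h$ is defined on $B(x,1/6)$, the image of this ball contains $B(h(x),1/10)$.
\item[(H2)] There is a $C^1$ map $\pi$, with the same domain and the same target leaf as $h$, such that $d_u(\pi,h)\leq1/100$. On each ball $B(x,1/6)$ contained in the domain, $\pi$ is an embedding of dilatation at most $2$.
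\end{itemize}

To obtain $\pi$, fix a smooth subbundle $P$ of $TM$ complementary to $E^u$. Let $\pi(x)$ be the point where a small disc in $\exp_x(P_x)$ meets the unstable plaque of $h(x)$. As $\delta_0\to0$ the derivative of $\pi$ gets close to an isometry, because $E^u$ is uniformly continuous.

If $h$ is any holonomy, then $f^k\circ h\circ f^{-k}$ is short for all large $k$. If $h$ is short, this holds for all $k\geq0$.

\begin{definition}
Let $X:[0,T]\to\tM$ be a path, and let $V$ be a bounded connected open subset of $\cF^u(X(0))$ containing $X(0)$. A \emph{sliding} of $V$ along $X$ is a family of holonomies $h_t:V\to\cF^u(X(t))$ such that $h_0$ is the inclusion and, for $t'$ near $t$, the map $h_{t'}\circ h_t^{-1}$ is the restriction of the local holonomy from $X(t)$ to $X(t')$.
\end{definition}

\begin{remark}\label{rk:sliding}
A sliding exists for small times, and it is unique. If it exists on $[0,t]$ for every $t<T_0$, with $h_t(V)\subset\bar B(X(t),D)$ for a fixed $D$, then one more local holonomy continues it to $T_0$, and beyond if $T_0<T$. Each $h_t$ extends to a holonomy defined near the closure of $V$. If $X$ lies in a stable leaf, then $h_t(X(0))=X(t)$. Finally, the conjugate of a sliding by a power of $f$ is a sliding.
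\end{remark}

\begin{lemma}\label{lem:tracks}
Let $(h_t)_{0\leq t\leq T}$ be a sliding of $V$ along a path $X$ of length at most $\ell$, where $\ell\geq1$. Assume that $h_t(V)\subset\bar B(X(t),D)$ for all $t$, where $D\geq2$. Then $f^N\circ h_T\circ f^{-N}$ is short for every integer
$$
N\geq\kappa\log D+\frac{\log\ell}{a_s}+C .
$$
\end{lemma}

\begin{proof}
Let $n$ be the least integer with $C_0e^{-a_un}D\leq1$, so that $n\leq(\log D)/a_u+C$. Conjugate the sliding by $f^{-n}$. The images now lie in closed balls of radius $1$, centered on the path $f^{-n}\circ X$, whose length is at most $C\ell e^{A_sn}$. Cut this path into at most $C\ell e^{A_sn}$ arcs, so short that along each of them the sliding is a single local holonomy which moves points by at most $1$. For $z\in V$ we get
$$
d_s\big(f^{-n}(z),f^{-n}(h_T(z))\big)\leq C\ell e^{A_sn}.
$$
Applying $f^{n+N}$ gives $d_s(f^N(z),f^N(h_T(z)))\leq C\ell e^{(A_s-a_s)n-a_sN}$. This is at most $\delta_0$ for $N$ as stated.
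\end{proof}

\subsection{Thin topological balls}
We shall use the Loewner property of Euclidean balls (see \cite[Chapters 8 and 9]{heinonen}). For $m\geq2$ there is $c_m>0$ such that, if a Lipschitz function $u$ on a ball of radius $4$ in $\RR^m$ equals $1$ on a continuum and $0$ on another one, both of diameter at least $1/2$, then $\int|\nabla u|^m\geq c_m$.

Let $Q$ and $Q'$ be the closed balls of $\RR^m$ centered at $0$, of radii $1/4$ and $1/8$.

\begin{lemma}\label{lem:thin}
Let $g$ be a $C^1$ embedding of $Q$ into an unstable leaf $L$, of dilatation at most $K$. If $g(Q)$ contains no ball of radius $1$, then $\diam g(Q')\leq CK^{m-1}$.
\end{lemma}

\begin{proof}
If $m=1$, then $g(Q)$ is an arc of length at most $2$. Assume $m\geq2$. Let $E=g(Q')$ and $Y=L\setminus g(\operatorname{int}Q)$. By the Jordan--Brouwer theorem, the closed set $Y$ is connected and unbounded.

Fix a smooth function $u_0$, equal to $1$ on $Q'$ and with support in the interior of $Q$. Let $u=u_0\circ g^{-1}$, extended by $0$ on $Y$. Since $\|(Dg)^{-1}\|^m\,|\det Dg|\leq K^{m-1}$, a change of variables gives
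\begin{equation}\label{eq:energy}
\int_L|\nabla u|^m\leq K^{m-1}\int_Q|\nabla u_0|^m .
\end{equation}

We may assume $\diam E\geq20$. As $E$ is connected, it contains at least $(\diam E)/20$ points $y_i$ at mutual distances at least $20$. Each ball $B(y_i,1)$ meets $Y$, by hypothesis. The closed connected sets $E$ and $Y$ both meet $B(y_i,1)$ and both leave $\bar B(y_i,3)$. So each of them contains a continuum of diameter at least $1$ which lies in $\bar B(y_i,3)$. By the Loewner property, applied in the chart at $y_i$, the integral of $|\nabla u|^m$ over $B(y_i,5)$ is at least $1/C$. These balls are disjoint, and the lemma follows from \eqref{eq:energy}.
\end{proof}

\section{Examples}\label{sec:examples}

Here are some situations in which \eqref{eq:main} holds.

\begin{example}
If $m=1$, the left-hand side of \eqref{eq:main} vanishes. Thus Theorem~\ref{thm:main2} covers every codimension one Anosov diffeomorphism, however wide its Mather spectrum is.
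\end{example}

\begin{example}
Suppose that $f$ preserves a continuous almost complex structure $J$. Since $J$ is bounded and commutes with $Df$, it preserves $E^s$ and $E^u$. If one of these bundles is a complex line, then $f$ is conformal on it. This is always the case when $\dim M\leq6$. Hence, in these dimensions, every $C^1$ Anosov diffeomorphism preserving a continuous almost complex structure is transitive and topologically conjugate to an affine automorphism.
\end{example}

\begin{example}
Let $A$ be a hyperbolic matrix in $\operatorname{SL}(2,\mathbb Z)$. For the automorphism $(x,y)\mapsto(Ax+y,Ay)$ of $\TT^4$, the distortion $K_n$ grows like $n^2$. It satisfies the hypothesis of Theorem~\ref{thm:main}, although it preserves no conformal structure on $E^u$. So one cannot hope to prove the theorem by first finding such a structure.
\end{example}

\begin{example}
The inequalities \eqref{eq:rates} survive a $C^1$-small perturbation, up to a small change of the exponents. Since \eqref{eq:main} is strict, the almost conformal diffeomorphisms form a $C^1$-open set.
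\end{example}

\section{Sliding along the stable leaves}\label{sec:sliding}

The aim of this section is Proposition~\ref{prop:slide}. We first construct the quantity which prevents the image of a ball under a holonomy from being fat.

\subsection{An almost invariant content on the unstable leaves}
For a bounded subset $E$ of an unstable leaf, let $\nu(E)$ be the least number of sets of diameter at most $1$ needed to cover $E$. Let
$$
v_k=\min_{x\in\tM}\ \nu\big(f^k(\bar B(x,1))\big).
$$
The quantity being minimized is invariant under deck transformations. So we can choose minimizing points $x_k$ in a compact set, and a sequence $k_i\to\infty$ along which they converge to some point $x_*$. We define the \emph{content} of $E$ by
$$
\mu(E)=\limsup_{i\to\infty}\ \frac{\nu(f^{k_i}(E))}{v_{k_i}}\ \in[0,+\infty].
$$
It is monotone, finitely subadditive, and invariant under deck transformations.

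\begin{lemma}\label{lem:content}
There is a constant $C_1$ such that:
\begin{enumerate}
\item $\mu(E)\leq\mu(f(E))\leq C_1\mu(E)$;
\item if $E$ is a compact subset of the domain of a holonomy $h$, then $\mu(h(E))\leq C_1\mu(E)$;
\item if $E$ contains a ball of radius $R$, then $\mu(E)\geq\lfloor R/4\rfloor$;
\item $\mu(\bar B(x_*,1/2))\leq C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_1$ be a bound for $\nu$ on the sets of diameter at most $\Lambda$. Then $\nu(E)\leq\nu(f(E))\leq C_1\nu(E)$, which gives (1).

By (H1), if a short holonomy $h'$ is defined on the $2$-neighborhood of a bounded set $E'$, then
\begin{equation}\label{eq:count}
\nu(h'(E'))\leq C_1\,\nu(E').
\end{equation}
For large $k$ this applies to $h'=f^k\circ h\circ f^{-k}$ and $E'=f^k(E)$. This gives (2).

A ball of radius $R$ contains $\lfloor R/4\rfloor$ closed balls of radius $1$ at mutual distances at least $2$, centered along a geodesic ray. No set of diameter at most $1$ meets the images under $f^k$ of two of them. This gives (3).

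For large $i$, the local holonomy from $x_{k_i}$ to $x_*$ is short on $B(x_{k_i},2)$, and the image of $\bar B(x_{k_i},1)$ contains $\bar B(x_*,1/2)$. Applying \eqref{eq:count} to its conjugate by $f^{k_i}$, we obtain $\nu(f^{k_i}(\bar B(x_*,1/2)))\leq C_1v_{k_i}$. This gives (4).
\end{proof}

Let $\cO\subset\tM$ be the set of points which have, in their unstable leaf, a neighborhood of finite content.

\begin{proposition}\label{prop:finite}
The set $\cO$ is open, $f$-invariant and saturated by $\cF^s$. It contains an entire unstable leaf. Moreover there is $C_2$ such that $\mu(\bar B(x,1/2))\leq C_2$ whenever $B(x,1)\subset\cO$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:content}, the set $\cO$ is nonempty, $f$-invariant and saturated by $\cF^s$. It is open in each unstable leaf, hence open. It is also invariant under deck transformations.

For $R>0$, let $Z_R$ be the set of points $x$ with $B(x,R)\subset\cO$. It is closed. Indeed, if $y_j\in Z_R$ and $y_j\to x$, then any given point of $B(x,R)$ lies on the stable leaf of a point of $B(y_j,R)$ for large $j$. It is nonempty, since it contains $f^n(x_*)$ for large $n$. The projections of the sets $Z_R$ to $M$ are thus nested nonempty compact sets. A common point provides an unstable leaf contained in $\cO$.

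If $x\in Z_1$, the compact set $\bar B(x,3/4)$ has finite content. For $y$ near $x$, its image under the local holonomy from $x$ to $y$ contains $\bar B(y,1/2)$. Hence $y\mapsto\mu(\bar B(y,1/2))$ is bounded near every point of $Z_1$. The last assertion follows by compactness.
\end{proof}

\subsection{The image of a dynamical ball}
We now combine the content with Lemma~\ref{lem:thin}.

\begin{lemma}\label{lem:ball}
Let $0\leq k\leq N$, and let $z$ be a point with $B(z,1)\subset\cO$. Let $h$ be a holonomy defined on $f^{-k}(B(z,1/2))$ such that $h'=f^N\circ h\circ f^{-N}$ is short. Then
$$
\diam h\big(f^{-k}(B(z,1/10))\big)\leq Ce^{2(m-1)bN}.
$$
\end{lemma}

\begin{proof}
By means of the chart at $z$ we view $Q$ and $Q'$ as subsets of $\cF^u(z)$. Then $B(z,1/10)\subset Q'$ and $Q\subset B(z,1/3)$. The domain of $h'$ is $f^{N-k}(B(z,1/2))$, and it contains the $1/6$-neighborhood of $Q_N=f^{N-k}(Q)$.

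Let $\pi$ be the $C^1$ approximation of $h'$ given by (H2). By (H1), the compact set $\pi(Q_N)$ is contained in the image of $h'$. Moreover $\pi$ is injective on $Q_N$. Indeed, suppose that $\pi(p)=\pi(q)$. Then $h'(q)$ is within $1/50$ of $h'(p)$, so it belongs to $h'(B(p,1/6))$. As $h'$ is injective, $q\in B(p,1/6)$. Then $p=q$ by (H2).

It follows that
$$
g=f^{-N}\circ\pi\circ f^{N-k}
$$
is a $C^1$ embedding of $Q$, of dilatation at most $2C_0^2e^{2bN}$, and that $d_u(g,h\circ f^{-k})\leq1$ on $Q$. Furthermore $g(Q)=h(E)$ for some compact set $E\subset f^{-k}(B(z,1/2))$. By Lemma~\ref{lem:content} and Proposition~\ref{prop:finite},
$$
\mu(g(Q))\leq C_1\mu(E)\leq C_1\mu(\bar B(z,1/2))\leq C_1C_2 .
$$
Fix $j\geq 1$ with $4^{j-1}>C_1C_2$. By Lemma~\ref{lem:content}(3), the set $g(Q)$ contains no ball of radius $4^j$. Hence $f^{-j}(g(Q))$ contains no ball of radius $1$. Lemma~\ref{lem:thin} applies to $f^{-j}\circ g$. Since $j$ is a constant, it yields $\diam g(Q')\leq Ce^{2(m-1)bN}$.
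\end{proof}

\subsection{Adapted domains}
Lemma~\ref{lem:ball} controls a holonomy only well inside its domain. The following domains are built so that this control extends up to the boundary.

Let $L$ be an unstable leaf. For $k\geq0$ and $y,z\in L$, put $d_k(y,z)=d_u(f^k(y),f^k(z))$. These are length metrics on $L$, and $4d_k\leq d_{k+1}\leq\Lambda d_k$. For an open set $G\subset L$, let
$$
G_k=\{y\in L;\ d_k(y,L\setminus G)>1\},
$$
with $G_k=L$ if $G=L$. The sets $G_k$ increase with $k$.

\begin{definition}\label{def:domain}
Let $G$ be an open subset of $L$ contained in $\cO$, and let $x\in G_0$. Put $U_{-1}=\{x\}$. For $k\geq0$, let $U_k$ be the union of the paths in $G_k$ which start in $U_{k-1}$ and have $d_k$-length less than $2\Lambda$. The \emph{adapted domain} $U(x,G)$ is the union of the sets $U_k$.
\end{definition}

It is an open connected subset of $G$. It is bounded, since $\sum 2\Lambda\,4^{-k}<3\Lambda$. If $G=L$, it contains $B(x,1)$.

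\begin{lemma}\label{lem:touch}
If $d_u(x,L\setminus G)=2$, then the closure of $U(x,G)$ meets $L\setminus G$.
\end{lemma}

\begin{proof}
We construct points $q_k\in U_k$ with $d_k(q_k,L\setminus G)=2$, starting from $q_0=x$. Given $q_k$, its $d_{k+1}$-distance to $L\setminus G$ lies between $8$ and $2\Lambda$. Follow a minimizing geodesic of $d_{k+1}$ from $q_k$ towards $L\setminus G$, and stop at the point $q_{k+1}$ at distance $2$ from this set. This path lies in $G_{k+1}$ and has length less than $2\Lambda$, so $q_{k+1}\in U_{k+1}$. The sequence $(q_k)$ converges, and its limit belongs to $L\setminus G$.
\end{proof}

\begin{lemma}\label{lem:domain}
Let $h$ be a holonomy defined on an adapted domain $U=U(x,G)$. If $N\geq0$ and $f^N\circ h\circ f^{-N}$ is short, then $\diam h(U)\leq Ce^{cN}$.
\end{lemma}

\begin{proof}
Let $k\geq0$ and $p\in U_k$. We first check that the open $d_k$-ball of radius $1/2$ about $p$ is contained in $U_{k+1}$. Its points are at $d_k$-distance more than $1/2$ from $L\setminus G$, hence they lie in $G_{k+1}$. They are joined to $p$, inside this ball, by paths of $d_{k+1}$-length less than $\Lambda/2$. This proves the assertion. We also have $B(f^k(p),1)\subset f^k(G)\subset\cO$. So for $k\leq N$, Lemma~\ref{lem:ball} applies to $z=f^k(p)$: the image under $h$ of the $d_k$-ball of radius $1/10$ about $p$ has diameter at most $Ce^{2(m-1)bN}$.

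Any point of $U$ is joined to $x$ by a finite concatenation of paths $\gamma_0,\gamma_1,\dots$, where $\gamma_k$ lies in $U_k$ and has $d_k$-length less than $2\Lambda$. For $k\leq N$, the path $\gamma_k$ is covered by a bounded number of balls as above. Therefore $\diam h(\gamma_k)\leq Ce^{2(m-1)bN}$. The paths $\gamma_k$ with $k>N$ form together a path of $d_N$-length at most $\Lambda$. By (H1), its image under $h$ has diameter at most $\Lambda+1$. Summing up,
$$
\diam h(U)\leq C(N+1)e^{2(m-1)bN},
$$
and we conclude by \eqref{eq:c}.
\end{proof}

\begin{proposition}\label{prop:slide}
An adapted domain $U(x,G)$ has a sliding along every piecewise $C^1$ path in $\cF^s(x)$ which starts at $x$.
\end{proposition}

\begin{proof}
Let $U=U(x,G)$, and let $X:[0,T]\to\cF^s(x)$ be such a path, of length at most $\ell$ with $\ell\geq1$. Suppose that the sliding exists on $[0,t]$, and put
$$
D=\max\Big(2,\ \sup_{r\leq t}\ \diam h_r(U)\Big).
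$$
This number is finite, and $h_r(U)\subset\bar B(X(r),D)$ for $r\leq t$. By Lemma~\ref{lem:tracks} there is an integer $N\geq0$, with $N\leq\kappa\log D+(\log\ell)/a_s+C$, such that $f^N\circ h_r\circ f^{-N}$ is short for all $r\leq t$. Lemma~\ref{lem:domain} then gives
$$
D\leq Ce^{cN}\leq C\,\ell^{\,c/a_s}\,D^{c\kappa}.
$$
As $c\kappa<1$, this bounds $D$ in terms of $\ell$, independently of $t$. By Remark~\ref{rk:sliding}, the sliding exists on $[0,T]$.
\end{proof}

\section{Almost conformal Anosov diffeomorphisms are transitive}\label{sec:proof}

\subsection{Boundary leaves and transitivity}

\begin{proposition}\label{prop:meet}
We have $\cO=\tM$, and every stable leaf meets every unstable leaf.
\end{proposition}

\begin{proof}
Let $L$ be an unstable leaf contained in $\cO$, and let $W$ be the union of the stable leaves which meet $L$. It is an open subset of $\cO$. We claim that $W=\tM$.

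If not, $W$ has a boundary point. By the local product structure, the unstable leaf $L'$ through this point meets both $W$ and its complement. So $G=L'\cap W$ is a nonempty proper open subset of $L'$. Replacing $L$, $W$ and $L'$ by their images under a large power of $f$, we can assume that $G$ contains a ball of radius $2$. Then there is $x\in G$ with $d_u(x,L'\setminus G)=2$.

Since $x\in W$, some piecewise $C^1$ path in $\cF^s(x)$ joins $x$ to $L$. By Proposition~\ref{prop:slide}, the domain $U(x,G)$ slides along it. By Remark~\ref{rk:sliding}, we obtain a holonomy with values in $L$ which is defined near the closure of $U(x,G)$. Hence this closure is contained in $W$. This contradicts Lemma~\ref{lem:touch}, and proves the claim.

By Proposition~\ref{prop:finite} there is at least one such leaf $L$. Therefore $\cO=\tM$, and the claim applies to every unstable leaf.
\end{proof}

\begin{corollary}\label{cor:transitive}
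An almost conformal Anosov diffeomorphism is transitive.
\end{corollary}

\begin{proof}
In the spectral decomposition \cite{smale}, some basic set is an attractor and some basic set is a repeller. The first one is a union of unstable leaves and the second one is a union of stable leaves. By Proposition~\ref{prop:meet} they intersect, hence they coincide. This basic set is saturated by both foliations, so it is open as well as closed. It is therefore the whole manifold.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}
It remains to verify the hypotheses of Theorem~\ref{thm:ham}. Since $\cO=\tM$, every point $x$ has an adapted domain $U_x=U(x,\cF^u(x))$, which contains $B(x,1)$.

\medskip
\textbf{Claim 1.} \emph{Every ball $B(x,R)$ slides along every piecewise $C^1$ stable path starting at $x$.}

For large $n$ the set $f^{-n}(B(x,R))$ is contained in $U_{f^{-n}(x)}$. Apply Proposition~\ref{prop:slide} to the image of the path under $f^{-n}$, and conjugate by $f^n$.

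\medskip
\textbf{Claim 2.} \emph{A stable leaf and an unstable leaf meet in exactly one point.}

Fix $o\in\tM$, and let $L=\cF^u(o)$ and $S=\cF^s(o)$. Letting $R\to\infty$ in Claim 1, a piecewise $C^1$ path in $S$ from $o$ to $y$ gives a map $h_y:L\to\cF^u(y)$. It is a homeomorphism, whose inverse is obtained from the reversed path. On a bounded set, it does not change when the path is slightly perturbed with fixed endpoints. As $S$ is simply connected, $h_y$ depends only on $y$. For $y'$ near $y$, the maps $h_{y'}$ and $h_y$ differ, on a given bounded set, by a local holonomy. Hence
$$
\Psi:L\times S\to\tM,\qquad\Psi(z,y)=h_y(z),
$$
is a local homeomorphism, which sends the two product foliations to $\cF^u$ and $\cF^s$.

Let us show that $\Psi$ is a covering map. Let $\mathcal B$ be a product neighborhood, and let $w=\Psi(z,y)$ be any point of $\mathcal B$. Each $p\in\mathcal B$ has coordinates $p^u$ and $p^s$, in the unstable and stable plaques of $w$. Slide the leaf $\cF^u(w)$ along the stable plaque from $w$ to $p^s$. This carries $p^u$ to $p$, and it carries $y$ to a point $y(p)\in S$ which depends continuously on $p$. By uniqueness of slidings, the resulting map is $h_{y(p)}\circ h_y^{-1}$. Thus $p\mapsto(h_y^{-1}(p^u),y(p))$ is a section of $\Psi$ over $\mathcal B$ through $(z,y)$. Every point of $\Psi^{-1}(\mathcal B)$ lies on such a section, so $\mathcal B$ is evenly covered.

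Since $\tM$ is simply connected, $\Psi$ is a homeomorphism. The claim follows.

\medskip
We can now project any unstable leaf onto any other one along the stable leaves. Restricted to a bounded set, these projections provide a sliding along any path of $\tM$.

\medskip
\textbf{Claim 3.} \emph{There is $p>0$ such that, if $d(x,y)\leq\ell$ with $\ell\geq1$, then the point $z$ of $\cF^s(x)\cap\cF^u(y)$ satisfies $d_s(x,z)+d_u(z,y)\leq C\ell^{\,p}$.}

Let $X:[0,1]\to\tM$ be a minimizing geodesic from $x$ to $y$. For each $t$, let $X_t$ be the projection of $X([0,1])$ to the leaf $\cF^u(X(t))$. Let $V_t$ be the union of the projections to this leaf of the domains $U_{X(r)}$, $0\leq r\leq1$. The set $V_t$ is open and connected, and it contains $X_t$, hence $X(t)$. The domains $U_{X(r)}$ lie in a compact subset of $\tM$ and $\Psi$ is a homeomorphism, so the number
$$
D=\max\big(2,\ \sup_t\ \diam V_t\big)
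$$
is finite.

For any $t$ and $t'$, the projection $V_t\to V_{t'}$ is obtained by sliding along a part of $X$. By Lemma~\ref{lem:tracks} there is an integer $N\geq0$, with
\begin{equation}\label{eq:N}
N\leq\kappa\log D+(\log\ell)/a_s+C,
\end{equation}
such that all these projections become short after conjugation by $f^N$. By Lemma~\ref{lem:domain}, the projection of each $U_{X(r)}$ to each leaf $\cF^u(X(t))$ has diameter at most $Ce^{cN}$.

Cut $X$ into at most $C\ell$ arcs, so short that an arc with origin $X(r)$ projects to $\cF^u(X(r))$ inside $B(X(r),1)\subset U_{X(r)}$. It follows that $\diam X_t\leq C\ell e^{cN}$. The projection of each $U_{X(r)}$ meets $X_t$. Therefore
$$
D\leq C\ell e^{cN}\leq C\,\ell^{\,1+c/a_s}\,D^{c\kappa}.
$$
As $c\kappa<1$, the number $D$ is bounded by a constant times a fixed power of $\ell$. By \eqref{eq:N}, the same holds for $\Lambda^N$.

The point $z$ is the projection of $x$ to $\cF^u(y)$. Both $z$ and $y$ belong to $V_1$, so $d_u(z,y)\leq D$. Moreover $d_s(f^N(x),f^N(z))\leq\delta_0$, so $d_s(x,z)\leq\Lambda^N\delta_0$. This proves the claim.

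\medskip
\textbf{Conclusion.} Claims 2 and 3 are statements about the two foliations. So Theorem~\ref{thm:ham} applies to the original diffeomorphism, and not only to the iterate chosen in \S\ref{sec:prelim}. Together with Corollary~\ref{cor:transitive}, this proves Theorem~\ref{thm:main2}, and hence Theorem~\ref{thm:main}. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
The functions $x\mapsto\log\big(\|Df^n|_{E^u(x)}\|\cdot\|(Df^n|_{E^u(x)})^{-1}\|\big)$ form a continuous subadditive sequence. By Schreiber's theorem \cite{schreiber}, $\lim\frac1n\log K_n$ is the supremum, over the ergodic invariant measures, of the difference between the largest and the smallest positive Lyapunov exponents. By Kalinin's theorem \cite[Theorem 1.4]{kalinin}, the Lyapunov exponents of a H\"older cocycle over an Anosov diffeomorphism, for any ergodic measure, are simultaneously approximated by those of periodic orbits. The difference in question vanishes on periodic orbits, hence for all ergodic measures. So Theorem~\ref{thm:main} applies.
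\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
By Theorem~\ref{thm:main}, $f$ is transitive. Under this additional assumption, the statement is the theorem of Kalinin--Sadovskaya \cite{KS}, as completed by Zhang \cite{zhang1}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Discrete time is essential in Lemma~\ref{lem:content}(2). For a flow, a holonomy of the weak stable foliation matches points which are asymptotic only after a shift in time, and the content is not preserved up to a uniform factor. This is consistent with the example of Franks and Williams, which is conformal on both bundles and is not transitive.

The general questions recalled in the introduction remain open. The distortion enters our argument only in Lemma~\ref{lem:ball}; Lemma~\ref{lem:content} and Proposition~\ref{prop:finite} hold for every Anosov diffeomorphism. What is missing in general is a way to exclude long thin fingers.

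We have no reason to think that \eqref{eq:main} is sharp. A natural next step would be the bunching condition which, for $C^2$ diffeomorphisms, makes the stable foliation of class $C^1$.

\medskip
\noindent\textbf{Conjecture.} \emph{An Anosov diffeomorphism of a closed connected manifold which satisfies \eqref{eq:rates} with $b<a_s$ is topologically conjugate to an affine automorphism of an infranilmanifold.}

\begin{thebibliography}{99}

\bibitem{BM} T. Barbot and C. Maquera, \emph{Transitivity of codimension-one Anosov actions of $\RR^k$ on closed manifolds}, Ergodic Theory Dynam. Systems \textbf{31} (2011), 1--22.

\bibitem{brin} M. Brin, \emph{Nonwandering points of Anosov diffeomorphisms}, Ast\'erisque \textbf{49} (1977), 11--18.

\bibitem{BrM} M. Brin and A. Manning, \emph{Anosov diffeomorphisms with pinched spectrum}, Lecture Notes in Math. \textbf{898}, Springer, 1981, 48--53.

\bibitem{franks} J. Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 61--93.

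\bibitem{FW} J. Franks and R. Williams, \emph{Anomalous Anosov flows}, Lecture Notes in Math. \textbf{819}, Springer, 1980, 158--174.

\bibitem{ghys} \'E. Ghys, \emph{Holomorphic Anosov systems}, Invent. Math. \textbf{119} (1995), 585--614.

\bibitem{ham} A. Hammerlindl, \emph{Polynomial global product structure}, Proc. Amer. Math. Soc. \textbf{142} (2014), 4297--4303.

\bibitem{heinonen} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem{hiraide} K. Hiraide, \emph{A simple proof of the Franks--Newhouse theorem on codimension-one Anosov diffeomorphisms}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 801--806.

\bibitem{kalinin} B. Kalinin, \emph{Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. \textbf{173} (2011), 1025--1042.

\bibitem{KS} B. Kalinin and V. Sadovskaya, \emph{On local and global rigidity of quasiconformal Anosov diffeomorphisms}, J. Inst. Math. Jussieu \textbf{2} (2003), 567--582.

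\bibitem{margulis} G. Margulis, \emph{Certain measures associated with U-flows on compact manifolds}, Funct. Anal. Appl. \textbf{4} (1970), 55--67.

\bibitem{newhouse} S. Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. \textbf{92} (1970), 761--770.

\bibitem{RS} D. Ruelle and D. Sullivan, \emph{Currents, flows and diffeomorphisms}, Topology \textbf{14} (1975), 319--327.

\bibitem{sad} V. Sadovskaya, \emph{On uniformly quasiconformal Anosov systems}, Math. Res. Lett. \textbf{12} (2005), 425--441.

\bibitem{schreiber} S. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations \textbf{148} (1998), 334--350.

\bibitem{smale} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967), 747--817.

\bibitem{verjovsky} A. Verjovsky, \emph{Codimension one Anosov flows}, Bol. Soc. Mat. Mexicana \textbf{19} (1974), 49--77.

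\bibitem{zhang1} J. Zhang, \emph{On uniformly quasiconformal Anosov diffeomorphisms with two dimensional distributions}, arXiv:2311.00251.

\bibitem{zhang2} J. Zhang, \emph{Codimension-one holomorphic Anosov diffeomorphisms}, arXiv:2609.37695.

\end{thebibliography}

\end{document}
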